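\documentclass{amsart}
\usepackage{amsmath,amssymb}

\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\Sph{\mathbb{S}^{d-1}}
\def\PosS{\{u>0\}}
\def\Sol{\mathcal{S}}
\def\Mon{\mathcal{C}}
\def\Tan{\mathcal{T}}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\dist}{dist}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title[Dead cores with concave absorption]{On the dead core problem with concave absorption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study non-negative solutions of $\Delta u=f(u)$ for an arbitrary concave absorption $f$. The free boundary is shown to be Lipschitz near every point where the dead core has positive density. It is $C^1$ there for all solutions if and only if $f$ satisfies a Wiener-type condition. Otherwise it can have edges, and these survive perturbations of the boundary data.
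\end{abstract}

\maketitle

\section{Introduction}
Let $\Omega$ be a domain in $\R^d$, $d\ge2$, and let $f$ be a non-decreasing function with $f(0)=0$. The \textit{dead core problem} is
\begin{equation}\label{Equation}
\begin{cases}
\Delta u=f(u)&\\
u\ge0&
\end{cases}\text{ in $\Omega$.}
\end{equation}
The set $K=\{u=0\}$ is the \textit{dead core}, and $\Gamma=\Omega\cap\partial\PosS$ is the \textit{free boundary}.

Equation \eqref{Equation} describes a reactant that diffuses into a catalyst and is consumed at the rate $f(u)$. The dead core is the region that the reactant never reaches. See \cite{A,BSS,D,FP} for the model and the classical theory. By the strong maximum principle of V\'azquez \cite{V}, a free boundary can occur only when
\begin{equation}\label{Vazquez}
W(t):=\int_0^t\frac{ds}{\sqrt{2F(s)}}<+\infty,\quad\text{ where }F(s)=\int_0^sf.
\end{equation}
In this case $U=W^{-1}$, extended by zero to the negative axis, solves $U''=f(U)$. We call $U$ the \textit{profile}.

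The best understood case is the obstacle problem, $f=\chi_{(0,+\infty)}$. Here Caffarelli \cite{C1,C3} proved the following alternative: at a free boundary point, either $K$ has density zero, or $\Gamma$ is a $C^1$-hypersurface nearby. For the powers $f(t)=t^\theta$ with $\theta\in(0,1)$, the same alternative follows from the works of Alt-Phillips \cite{AP} and Bonorino \cite{Bo}. Wu-Yu \cite{WY} extended it to convex fully nonlinear operators. For higher regularity with these powers, see \cite{FK,RR,Z}.

Much less is known when $f$ is not close to a power. The closest result is due to Allen-Kriventsov-Shahgholian \cite{AKS}. They show that \textit{flat} free boundaries of minimizers are smooth if, among other hypotheses,
\begin{equation}\label{Doubling}
1+\gamma_1\le\frac{tf(t)}{F(t)}\le1+\gamma_2\quad\text{ for some }-\tfrac13<\gamma_1<\gamma_2<1.
\end{equation}
Caffarelli-Farah-Restrepo \cite{CFR} obtained finite perimeter for a class of equations without scaling invariance. To our knowledge, it has remained open which absorptions $f$ satisfy Caffarelli's alternative.

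In this work, we answer this question for all concave absorptions. Apart from \eqref{Vazquez}, our only assumption is that
\begin{equation}\label{Concave}
f\text{ is positive and concave on }(0,+\infty),\text{ and }f(0)=0.
\end{equation}
A jump at $0$ is allowed, and no smoothness is required. Only the values of $f$ near $0$ matter. We do not treat non-concave $f$, and we do not study the set of points with zero density.

Two difficulties appear. The equation has no scaling, and the profile need not satisfy a doubling condition such as the one implied by \eqref{Doubling}. For $f(t)=t|\log t|^p$ with $p>2$, for instance, $U$ vanishes to infinite order, and the rescalings $u(rx)/U(r)$ are not even locally bounded. We rescale the function
$$w=W(u)$$
instead. Its blow-ups may solve an eikonal equation at low levels and a second order equation at high levels. In the first regime the convergence is only uniform, so the usual way of transferring monotonicity from a blow-up to the solution is lost.

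Our first result is the part of Caffarelli's theory that holds for every concave $f$.

\begin{thm}\label{FirstResult}
Assume \eqref{Vazquez} and \eqref{Concave}, and let $u$ solve \eqref{Equation}. At every $x_0\in\Gamma$, the density
$$\Theta(x_0)=\lim_{r\to0}\frac{|K\cap B_r(x_0)|}{|B_r|}$$
exists and belongs to $[0,\frac12]$.

If $\Theta(x_0)>0$, then near $x_0$ the set $K$ is the subgraph of a Lipschitz function, and $(K-x_0)/r$ converges to a convex cone as $r\to0$.

The set $\{0<\Theta<\frac12\}$ is covered by countably many Lipschitz graphs of dimension $d-2$.
\end{thm}

Points with $0<\Theta<\frac12$ are called \textit{edge points}. Whether they exist is decided by the integrals
\begin{equation}\label{WienerIntegral}
I_\eps=\int_0^1\frac{U(\eps r)}{U(r)}\,\frac{dr}{r},\qquad\eps\in(0,1).
\end{equation}

\begin{thm}\label{SecondResult}
In the setting of Theorem \ref{FirstResult}, suppose that
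\begin{equation}\label{Wiener}
I_\eps=+\infty\quad\text{ for every }\eps\in(0,1).
\end{equation}
Then there are no edge points, and $\Gamma$ is a $C^1$-hypersurface near every point with $\Theta>0$.
\end{thm}

Condition \eqref{Wiener} is much weaker than a doubling condition. It holds as soon as $f(t)\ge ct^\theta$ near $0$ for some $c>0$ and $\theta<1$. It is also necessary, already for the classical problem with constant data in a convex domain.

\begin{thm}\label{ThirdResult}
Assume \eqref{Vazquez} and \eqref{Concave}, and suppose that $I_{\eps_0}<+\infty$ for some $\eps_0\in(0,1)$. Let $\alpha\in(0,\frac\pi2)$ satisfy $\sin\alpha<\eps_0^2$, and let $\tau>0$.

Then there are a smooth bounded convex domain $\Omega$ and constants $0<m_1<m_2$ such that every solution $u\in C(\overline\Omega)$ with $m_1\le u\le m_2$ on $\partial\Omega$ satisfies
$$\mathcal{H}^{d-2}\big(\{x\in\Gamma:\ |\Theta(x)-\alpha/\pi|<\tau\}\big)>0.$$
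\end{thm}

Thus, for concave $f$, \textit{Caffarelli's alternative holds if and only if \eqref{Wiener} holds}, and the dimension $d-2$ in Theorem \ref{FirstResult} is optimal.

The edges are present for an open set of boundary data. This is in contrast with the generic regularity known for the obstacle problem \cite{FRS}. For $f(t)=t|\log t|^p$ with $p>2$, all the integrals $I_\eps$ are finite. In that case $\alpha$ can be arbitrarily close to $\frac\pi2$, and flatness does not imply differentiability. The threshold itself is illustrated by
$$f(t)=t^{1-(\log|\log t|)^{-p}},\qquad p>0,$$
for which \eqref{Wiener} holds exactly when $p<1$. See Remark \ref{Examples}. A sharp integral condition of a different kind, for the obstacle problem with a right-hand side depending on $x$, is due to Blank \cite{Bl}.

Two observations take the place of $C^1$-convergence. By concavity, each function $u+\xi\cdot\nabla u$ is a subsolution of the \textit{nonlinear} equation. So it is enough to know its sign on one level set of $u$. Moreover, on well-chosen level sets, this sign can be read from the values of $w$ at a macroscopic distance.

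The paper is organized in the following way. Section 2 contains the properties of the profile and the comparison arguments. In Section 3, we prove a gradient estimate for $w$, deduce convexity at the natural scale, and select the good level sets. Blow-ups are studied in Section 4. Theorems \ref{FirstResult} and \ref{SecondResult} are proved in Section 5, and Theorem \ref{ThirdResult} in Section 6.

\section{Preliminaries and notations}
From now on, $f$ is fixed and satisfies \eqref{Vazquez} and \eqref{Concave}. The first subsection concerns the profile. The second concerns solutions and subsolutions.

\subsection{The profile}
By \eqref{Concave}, the function $f$ is non-decreasing and $f(t)/t$ is non-increasing. Hence
\begin{equation}\label{FAndf}
F(t)\le tf(t)\le2F(t).
\end{equation}
We write $f'$ for the right derivative. Since $f$ grows at most linearly, $U$ is defined on all of $\R$. It is convex, with $U'=\sqrt{2F(U)}$. For $r>0$, let
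$$\ell(r)=\frac{U(r)}{U'(r)}\quad\text{ and }\quad H(r)=\frac{U''(r)}{U'(r)},$$
and set $\ell(0)=0$. The number $\ell(r)$ is the natural length scale of the equation at the level $u=U(r)$.

\begin{lem}\label{Profile}
We have the following:

1) $\ell$ is continuous on $[0,+\infty)$, and $0\le\ell'\le\frac12$.

2) $\frac12\le\ell^2f(U)/U\le1$.

3) $H$ is non-increasing, and $H(r)\ge\frac1{2\ell(r)}\ge\frac1r$.

4) $U(t+s)\le U(t)e^{s/\ell(t)}$ for all $t>0$ and $s\in\R$.
\end{lem}

\begin{proof}
Convexity of $U$ gives $\ell(r)\le r$. By \eqref{FAndf},
$$1-\ell'=\ell H=\frac{\ell^2f(U)}{U}=\frac{Uf(U)}{2F(U)}\in[\tfrac12,1].$$
Next, $f(t)^2\ge2\int_0^tff'\ge2F(t)f'(t)$. So $f^2/F$ is non-increasing, and so is $H=f(U)/\sqrt{2F(U)}$. The last statement holds because $(\log U)'=1/\ell$ is non-increasing.
\end{proof}

Condition \eqref{Wiener} can be expressed through the integrals
$$J_A=\int_0^1e^{-Ar/\ell(r)}\,\frac{dr}{r},\qquad A>0.$$

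\begin{lem}\label{WienerLem}
If $J_A<+\infty$, then $I_\eps<+\infty$ for $\eps=e^{-A}$.

If $I_\eps<+\infty$, then $J_{1/\eps}<+\infty$, and $\ell(r)/r\to0$ as $r\to0$.
\end{lem}

\begin{proof}
For $\eps=e^{-A}$, Jensen's inequality gives
$$\frac{U(\eps r)}{U(r)}=\exp\Big(-\int_{\eps r}^r\frac{s}{\ell(s)}\frac{ds}{s}\Big)\le\frac1A\int_{\eps r}^re^{-As/\ell(s)}\frac{ds}{s}.$$
Integrating in $r$, we get $I_\eps\le J_A$.

Conversely, $U(\eps r)/U(r)\ge e^{-r/\ell(\eps r)}$ by Lemma \ref{Profile}. So $I_\eps<+\infty$ implies $J_{1/\eps}<+\infty$. The contribution of $[r,2r]$ to $J_{1/\eps}$ is at least $e^{-2r/(\eps\ell(r))}\log2$, and it tends to $0$ with $r$.
\end{proof}

\begin{rem}\label{Examples}
We check the examples from the introduction. If $f(t)\ge ct^\theta$ near $0$ with $\theta<1$, then $U(r)\ge c'r^{2/(1-\theta)}$ near $0$. This excludes $rU'/U\to+\infty$, so \eqref{Wiener} holds.

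The two other examples are concave and increasing near $0$, and we extend them linearly. Write $U(r)=e^{-X}$. Then $\ell$ is comparable to $\sqrt{U/f(U)}$, and $dr=-\ell\,dX$.

For $f(t)=t|\log t|^p$, this gives $r\asymp X^{1-p/2}$ and $r/\ell\asymp X$. Every $J_A$ is finite, and so is every $I_\eps$.

For $f(t)=t^{1-(\log|\log t|)^{-p}}$, it gives $r/\ell\asymp(\log X)^p$. So \eqref{Wiener} says that $\int^{+\infty}e^{-A(\log X)^p}(\log X)^{-p}dX$ diverges for every $A$, that is, $p<1$.
\end{rem}

\subsection{Solutions and subsolutions}
A solution of \eqref{Equation} is a continuous function that satisfies the equation in the sense of distributions. It belongs to $W^{2,p}_{loc}$ for all $p<+\infty$. In particular, it is $C^1$, with $\nabla u=0$ on $K$. In $\PosS$ it is $C^2$. We always write $w=W(u)$, and $D_eu=e\cdot\nabla u$.

\begin{defi}
For $L\ge1$, we write $u\in\Sol_L(\Omega)$ if $u$ solves \eqref{Equation} and $|\nabla w|\le L$ in $\PosS$.

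A continuous function $z$ is a \textit{subsolution} if $\Delta z\ge f(z)$ in $\{z>0\}$ in the sense of distributions.
\end{defi}

Suppose that $z$ is a subsolution, and that $h\ge0$ satisfies $\Delta h\le f(h)$ in $\{z>h\}$. Then $z-h$ is subharmonic in that set. This gives the \textit{comparison principle} in bounded open sets. Our barriers come from the following identity, valid for smooth $\varphi>0$:
\begin{equation}\label{Identity}
\Delta\big(U(\varphi)\big)-f\big(U(\varphi)\big)=U'(\varphi)\big[\Delta\varphi-H(\varphi)(1-|\nabla\varphi|^2)\big].
\end{equation}

\begin{lem}\label{Barrier}
Let $E\subset B_\rho(x_0)$ be open, and let $z\in C(\overline E)$ be a subsolution in $E$.

1) If $E=B_\rho(x_0)$ and $z\le U(\rho/\sqrt d)$ on $\partial E$, then $z(x_0)\le0$.

2) Let $\psi\ge0$ be $1$-Lipschitz on $\R^d$, and let $m>0$. If $z\le U(\psi)$ on $\partial E$ and $z\le U(m)$ in $E$, then
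$$z\le U\big(\psi+C\sqrt{\rho\,\ell(m)}\big)\text{ in $E$}$$
for a dimensional constant $C$.
\end{lem}

\begin{proof}
For $\varphi=|x-x_0|/\sqrt d$, we have $\Delta\varphi=(1-|\nabla\varphi|^2)/\varphi$ away from $x_0$. By \eqref{Identity} and Lemma \ref{Profile}, the $C^1$ function $U(\varphi)$ is a supersolution. This gives the first statement.

For the second, let $\psi_\delta$ be the mollification of $\psi$ at scale $\delta\rho$. Then $|\Delta\psi_\delta|\le C_1/(\delta\rho)$ for a dimensional $C_1$. We choose $\delta^2=2C_1\ell(m)/\rho$. If $\delta\ge1$, it suffices to compare $z$ with the constant $U(\max_{\overline E}\psi)$. If $\delta<1$, let
$$\varphi=(1-\delta)\psi_\delta+\delta\psi(x_0)+3\delta\rho,$$
so that $\psi+\delta\rho\le\varphi\le\psi+5\delta\rho$ in $\overline E$. In the set $\{z>U(\varphi)\}$ we have $\varphi<m$, hence
$$H(\varphi)(1-|\nabla\varphi|^2)\ge\frac{\delta}{2\ell(m)}=\frac{C_1}{\delta\rho}\ge\Delta\varphi.$$
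By \eqref{Identity} and comparison, this set is empty.
\end{proof}

We obtain two forms of \textit{non-degeneracy}. The second is sharp when $\ell(m)$ is much smaller than $\rho$.

\begin{cor}\label{NonDeg}
Let $u$ be a solution near $\overline{B_\rho(x_0)}$, and let $m=\max_{\partial B_\rho(x_0)}w$. If $x_0\in\overline{\PosS}$, then $m\ge\rho/\sqrt d$. In all cases,
\begin{equation}\label{Ascent}
w(x_0)\le(m-\rho)_++C\sqrt{\rho\,\ell(m)}.
\end{equation}
\end{cor}

\begin{proof}
The first claim follows from part 1) of Lemma \ref{Barrier} and continuity. For the second, note that $u$ is subharmonic, and use part 2) with $\psi=(m-\rho+|x-x_0|)_+$.
\end{proof}

Concavity enters through the next lemma.

\begin{lem}\label{Tangent}
If $u$ is a solution and $\xi\in\R^d$, then $z=u+\xi\cdot\nabla u$ is a subsolution.
\end{lem}

\begin{proof}
We have $\{z>0\}\subset\PosS$, and $f(u)$ is locally Lipschitz in the latter set. Almost everywhere in $\{z>0\}$, the chain rule and concavity give
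$$\Delta z=f(u)+f'(u)(z-u)\ge f(z).\qedhere$$
\end{proof}

This leads to an improvement of monotonicity in the spirit of \cite{C3} and \cite[Lemma 2.2]{WY}. Our version involves a single level set, and its constants do not depend on $f$.

\begin{lem}\label{ImproveMonotonicity}
Let $u\in\Sol_L(B_{2s})$, $A\ge s$ and $0<t\le\frac{s^2}{16dAL}$. Suppose that $\xi\in\R^d$ satisfies
$$\xi\cdot\nabla u\le A|\nabla u|\text{ in $B_{2s}$},\quad\text{ and }\quad u+\xi\cdot\nabla u\le0\text{ on $B_{2s}\cap\{w=t\}$.}$$
Then $u+\xi\cdot\nabla u\le0$ in $B_s\cap\{w\le t\}$.
\end{lem}

\begin{proof}
The function $z=(u+\xi\cdot\nabla u)_+\chi_{\{w<t\}}$ is continuous in $B_{2s}$, and it is a subsolution by Lemma \ref{Tangent}. Moreover,
$$z\le U(t)+ALU'(t)\le2ALU'(t).$$
On the other hand, $U''$ is non-decreasing, $U''(t)\ge U'(t)/t$, and $s/\sqrt d\ge2t$. Thus
$$U(s/\sqrt d)\ge\tfrac12(s/\sqrt d-t)^2U''(t)\ge\frac{s^2}{8dt}U'(t)\ge2ALU'(t).$$
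For $x\in B_s$, Lemma \ref{Barrier} in $B_s(x)$ gives $z(x)\le0$.
\end{proof}

\section{Gradient estimate and consequences}
We begin with a local version of Modica's inequality \cite{M}, proved by Bernstein's method. It provides the compactness for all later arguments. In particular, a solution belongs to some $\Sol_L$ in each ball compactly contained in $\Omega$.

\begin{prop}\label{Gradient}
Let $u$ be a solution near $\overline{B_\rho(x_0)}$ with $u(x_0)>0$, and let $m=\max_{\overline{B_\rho(x_0)}}w$. Then
$$|\nabla w(x_0)|\le1+C\frac{\ell(m)}{\rho}$$
for a dimensional constant $C$.
\end{prop}

\begin{proof}
We first approximate $u$ by positive solutions, and then estimate these.

\textit{Step 1: Approximation.}

For $k\ge2$, let $\vartheta_k$ be a smooth probability density supported in $(1-\frac1k,1)$, and let
$$f_k(t)=\int\min\{f(st),kst\}\,\vartheta_k(s)\,ds.$$
On $(0,+\infty)$, these functions are smooth, positive and concave, and they converge to $f$ locally uniformly. Also, $f_k(t)\le\min\{f(t),kt\}$.

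Let $u_k$ solve $\Delta u_k=f_k(u_k)$ in $B_\rho(x_0)$ with the boundary values of $u$. Then $u\le u_k\le U(m)$, and $u_k>0$ by the strong maximum principle. The Laplacians are uniformly bounded, so a subsequence converges uniformly, in $C^1_{loc}$, and weakly in $W^{2,p}_{loc}$. The limit solves the equation where it is positive, and its Laplacian vanishes almost everywhere on its zero set. By comparison, the limit is $u$.

\textit{Step 2: The estimate for $u_k$.}

Let $F_k(t)=\int_0^tf_k$, let $W_k$ be a primitive of $(2F_k)^{-1/2}$, and put $v=W_k(u_k)$ and $P=|\nabla v|^2-1$. Then
$$\Delta v=-H_k(v)P,\quad\text{ where }H_k\circ W_k=f_k/\sqrt{2F_k}.$$
As in Lemma \ref{Profile}, we have $H_k'\le0$ and $H_k(v)\ge\frac1{2\lambda_k}$, where
$$\lambda_k=U(m)/\sqrt{2F_k(U(m))}\to\ell(m).$$
In $\{P>0\}$, Bochner's formula gives
$$\tfrac12\Delta P=|D^2v|^2-H_k'P(1+P)-H_k\nabla v\cdot\nabla P\ge\tfrac1dH_k^2P^2-H_k\nabla v\cdot\nabla P.$$

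Let $\zeta\in[0,1]$ be a standard cut-off function in $B_\rho(x_0)$ with $\zeta(x_0)=1$. Suppose that $X=\max\zeta^2P$ is positive. At a maximum point, $|\nabla P|\le CP/(\zeta\rho)$ and $\Delta P\le CP/(\zeta\rho)^2$. With $\mu=\lambda_k/\rho$, the previous inequality yields
$$X\le C\big(\mu^2+\mu\sqrt{1+X}\big).$$
So $X\le C(\mu+\mu^2)$. In all cases,
$$|\nabla u_k(x_0)|\le(1+C\mu)\sqrt{2F_k(u_k(x_0))},$$
and we let $k\to+\infty$.
\end{proof}

The first consequence is that solutions are almost convex at the scale $\ell$. We minimize the ratio $D_{ee}u/f(u)$ and apply the strong maximum principle to a limit. For global solutions and power nonlinearities, this is the argument of Wu-Yu \cite[Lemma 4.1]{WY}.

\begin{prop}\label{Convexity}
Let $u_j\in\Sol_L(B_{R_j}(x_j))$ with $u_j(x_j)>0$, and let $\lambda_j=\ell(W(u_j(x_j)))$. If $R_j/\lambda_j\to+\infty$, then a subsequence of
$$v_j(y)=\frac{u_j(x_j+\lambda_jy)}{u_j(x_j)}$$
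converges in $C^1_{loc}(\R^d)$ to a convex function.
\end{prop}

\begin{proof}
There are three steps. We establish compactness, produce a limit for which the ratio is extremal, and show that the extremal value is zero.

\textit{Step 1: Compactness.}

We have $\Delta v_j=g_j(v_j)$, where $g_j(s)=\lambda_j^2f(u_j(x_j)s)/u_j(x_j)$. Lemma \ref{Profile} gives $v_j\le e^{L|y|}$ and $\frac12\le g_j(1)\le1$. By concavity,
$$\tfrac12\min\{1,s\}\le g_j(s)\le\max\{1,s\}.$$
Along a subsequence, $g_j$ converges locally uniformly on $(0,+\infty)$ to a positive concave function $g$, and $v_j\to v$ in $C^1_{loc}(\R^d)$. By Schauder estimates, the convergence is in $C^2_{loc}(\{v>0\})$. We have $v\ge0$, $v(0)=1$, and $\Delta v=g(v)$ in $\{v>0\}$.

\textit{Step 2: An extremal limit.}

For $M>0$, let $\kappa(M)$ be the supremum of $-D_{ee}u(x)/f(u(x))$ over all $e\in\Sph$ and all $u\in\Sol_L(B_R(x))$ with $u(x)>0$ and $R\ge M\ell(w(x))$. This is non-increasing in $M$. Let $\kappa$ be its limit as $M\to+\infty$.

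For fixed $y$, we have $\ell(W(u_j(x_j+\lambda_jy)))\le(1+L|y|)\lambda_j$. Therefore every limit from \textit{Step 1} satisfies
\begin{equation}\label{LowerHessian}
D^2v\ge-\kappa g(v)I\text{ in $\{v>0\}$.}
\end{equation}
Choose a sequence along which the ratio tends to $\kappa$ and $M\to+\infty$. We get a limit $v$ and a direction $e$ with $D_{ee}v(0)=-\kappa g(1)$. In particular, $\kappa<+\infty$.

\textit{Step 3: Conclusion.}

Suppose that $\kappa>0$. For the extremal limit, $Z=D_{ee}v+\kappa g(v)$ is continuous and non-negative in $\{v>0\}$, and $Z(0)=0$. If $\tilde g$ is a mollification of $g$, then $\tilde g''\le0$, so
$$D_{ee}\big(\tilde g(v)\big)+\kappa\Delta\big(\tilde g(v)\big)\le\tilde g'(v)Z\le CZ$$
locally in $\{v>0\}$, with $C$ independent of the mollification. In the limit, $\Delta Z\le CZ$ in the sense of distributions. By the strong maximum principle, $Z=0$ in the component of $\{v>0\}$ that contains $0$.

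Thus $s\mapsto v(se)$ is strictly concave on the maximal interval around $0$ where it is positive. This interval has a finite endpoint, at which $v=0$ and $D_ev\ne0$. That is impossible for a non-negative $C^1$ function.

Hence $\kappa\le0$. Now take any limit $v$ and restrict it to a line. By \eqref{LowerHessian}, its derivative is non-decreasing on each interval where $v>0$. This derivative is continuous and vanishes where $v=0$, so it is non-decreasing on the entire line.
\end{proof}

By contradiction, we obtain the following quantitative form.

\begin{cor}\label{Taylor}
Given $L$ and $A$, there is $M$ with the following property. If $u\in\Sol_L(B_R(x))$, $u(x)>0$ and $R\ge M\ell(w(x))$, then
$$u(x)+\xi\cdot\nabla u(x)\le u(x+\xi)+\tfrac14u(x)\quad\text{ for }|\xi|\le A\ell(w(x)).$$
\end{cor}

When $\ell(r)$ is much smaller than $r$, we have to bridge the gap between these two scales. The errors made at the intermediate scales are summable at levels above which $\ell$ does not grow too quickly. We now select such levels.

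Given $r>0$, let $s_i=2^{-i-1}r$ for $i\ge1$. As $\ell$ is non-decreasing,
$$\int_{r/4}^{r/2}\big[\ell(t+s_i)^{1/4}-\ell(t)^{1/4}\big]dt\le s_i\,\ell(r)^{1/4}.$$
Consequently, we can fix a \textit{good level} $t_r\in[\frac r4,\frac r2]$, independent of the solution, such that
\begin{equation}\label{GoodLevel}
\sum_{i\ge1}\frac{\ell(t_r+s_i)^{1/4}-\ell(t_r)^{1/4}}{s_i^{1/4}}\le C\Big(\frac{\ell(r)}{r}\Big)^{1/4}
\end{equation}
for an absolute constant $C$.

At a good level, $u$ increases in every direction that makes a definite acute angle with all macroscopic directions of steepest ascent. The proof follows maxima on spheres, a device familiar from the infinity Laplacian \cite{CEG}.

\begin{lem}\label{Direction}
Given $L\ge1$ and $\eta\in(0,1)$, there is $\delta>0$ such that the following holds. Suppose that $\ell(r)\le\delta r$, $u\in\Sol_L(B_r(x))$ and $w(x)=t_r$. Let $\rho=\frac{r}{8L}$ and $e\in\Sph$. Then either
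\begin{equation}\label{OptionA}
\eta rD_eu(x)\ge u(x),
\end{equation}
or there is $\omega\in\Sph$ with
\begin{equation}\label{OptionB}
\omega\cdot e\le\eta\quad\text{ and }\quad w(x+\rho\omega)\ge w(x)+(1-\eta)\rho.
\end{equation}
\end{lem}

\begin{proof}
Here $C$ depends only on $d$ and $L$. We fix a small $\sigma>0$, depending on $d$, $L$ and $\eta$, and then take $\delta\le\frac{\sigma^5}{16L}$ small.

Write $t=t_r$, $\lambda=\ell(t)$ and $\rho_i=2^{-i}\rho=\frac{s_i}{4L}$. Since $\rho_1\ge\sigma^{-5}\lambda$, there is a largest $k\ge1$ with $\rho_k\ge\sigma^{-4}\lambda$. It satisfies
$$\rho_k\le2\sigma^{-4}\lambda\le\sigma\rho.$$
Let $\delta_i=\ell(t+s_i)/\rho_i$. Then $\delta_{i+1}\le2\delta_i$, and \eqref{GoodLevel} gives
\begin{equation}\label{Summable}
\sum_{i=1}^k\delta_i^{1/4}\le\sum_{i=1}^k(\lambda/\rho_i)^{1/4}+C\delta^{1/4}\le C\sigma.
\end{equation}

\textit{Step 1: The smallest scale.}

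Let $y_{k+1}=x-\eta\rho_ke$. Suppose first that $u(y_{k+1})\le\frac12u(x)$. For $\delta$ small, Corollary \ref{Taylor} applies with $A=2\sigma^{-4}$. It gives $\eta\rho_kD_eu(x)\ge\frac14u(x)$, and \eqref{OptionA} follows.

So we may assume that $u(y_{k+1})>\frac12u(x)$. By Lemma \ref{Profile},
$$w(y_{k+1})\ge t-\lambda\ge r/8.$$

\textit{Step 2: A path of steepest ascent.}

For $i=k,\dots,1$, let $y_i=y_{i+1}+\rho_i\omega_i$ be a maximum point of $w$ on $\partial B_{\rho_i}(y_{i+1})$. Then $|y_i-x|<2\rho_i$. Since $u$ is subharmonic, $w(y_i)\ge r/8$ for all $i$.

In $B_{4\rho_i}(x)$, we have $w\le t+s_i$. The error in \eqref{Ascent} for the ball $B_{\rho_i}(y_{i+1})$ is thus at most $C\delta_i^{1/2}\rho_i<r/8$. Together with Proposition \ref{Gradient}, this gives
\begin{equation}\label{TwoBounds}
\begin{cases}
w(y_i)\ge w(y_{i+1})+(1-C\delta_i^{1/2})\rho_i,&\\
|\nabla w|\le1+C\delta_i\ \text{ in $B_{2\rho_i}(x)$.}&
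\end{cases}
\end{equation}
For $i<k$, we use these to bound $w(y_i)-w(y_{i+2})$ from both sides:
$$\tfrac32(1-C\delta_i^{1/2})\le(1+C\delta_i)\,|\omega_i+\tfrac12\omega_{i+1}|.$$
Since $|\omega_i+\frac12\omega_{i+1}|^2=\frac94-\frac12|\omega_i-\omega_{i+1}|^2$, we find $|\omega_i-\omega_{i+1}|\le C\delta_i^{1/4}$. By \eqref{Summable}, every $\omega_i$ is within $C\sigma$ of $\omega:=\omega_k$.

\textit{Step 3: Conclusion.}

Adding up the steps, we get $|y_1-x-\rho\omega|\le C\sigma\rho$ and $w(y_1)\ge t+(1-C\sigma)\rho$. Hence
$$w(x+\rho\omega)\ge t+(1-C\sigma)\rho.$$
Also, $y_k=x+\rho_k(\omega-\eta e)$. By \textit{Step 1} and \eqref{TwoBounds},
$$(1-C\sigma)\rho_k\le w(y_k)-w(x)\le(1+C\sigma)\rho_k|\omega-\eta e|.$$
Squaring gives $2\eta\,\omega\cdot e\le\eta^2+C\sigma$. So \eqref{OptionB} holds when $C\sigma\le\eta^2$.
\end{proof}

\section{Blow-up profiles at a free boundary point}
In this section, we show that blow-ups of the dead core are convex, and that they are determined by the directions in which $u$ is monotone.

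Let $u\in\Sol_L(B_R)$ with $0\in\Gamma$. For a sequence $r_j\to0$, define
$$w_j(x)=\frac{w(r_jx)}{r_j}\quad\text{ and }\quad\ell_j(t)=\frac{\ell(r_jt)}{r_j}.$$
Both families are uniformly Lipschitz and vanish at the origin. After passing to a subsequence, $w_j\to w_0$ and $\ell_j\to\ell_0$ locally uniformly. We call $w_0$ a \textit{blow-up}, and set
$$K_0=\{w_0=0\},\qquad T=\sup\{t\ge0:\ \ell_0(t)=0\}\in[0,+\infty].$$
Below the level $T$, the limit problem is of first order. Above it, the problem is of second order.

By Corollary \ref{NonDeg},
\begin{equation}\label{Vanishing}
w_j=0\text{ on any compact subset of $\Int K_0$, for large $j$.}
\end{equation}
In particular, $0\in\partial K_0$. We also introduce the convex cone
$$\Mon=\{\xi\in\R^d:\ \xi\cdot\nabla u\le0\text{ in some neighborhood of }0\},$$
which does not depend on the sequence $r_j$. The main result of this section is the following.

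\begin{prop}\label{BlowUp}
For every blow-up, $K_0$ is convex, and
$$\Int K_0\subset\Mon\subset K_0.$$
\end{prop}

We start with the geometry of $w_0$.

\begin{lem}\label{QuasiConvex}
The function $w_0$ is locally $1$-Lipschitz in $\{w_0<T\}$, and $\{w_0\le t\}$ is convex for every $t\ge0$.

For $t>T$, a subsequence of $v_j(x)=u(r_jx)/U(r_jt)$ converges in $C^1_{loc}(\R^d)$ to a convex function $v$.
\end{lem}

\begin{proof}
Let $t>T$. By Corollary \ref{NonDeg}, there is a bounded sequence $x_j$ with $w_j(x_j)=t$. We apply Proposition \ref{Convexity} at the points $r_jx_j$. The corresponding scales are $r_j\ell_j(t)$, and $\ell_j(t)\to\ell_0(t)>0$. This gives the last statement.

Where $w_j\ge t$, we have $\log v_j=\int_t^{w_j}ds/\ell_j(s)$, with $\ell_j(t)\le\ell_j(s)\le s/2$. It follows that $\{w_0\le t\}=\{v\le1\}$, which is convex. By intersection, $\{w_0\le T\}$ is also convex if $T<+\infty$.

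It remains to consider the levels below $T$. The Lipschitz bound follows from Proposition \ref{Gradient}. From \eqref{Ascent}, we get
\begin{equation}\label{ExactAscent}
w_0(x)\le(m-\rho)_+\quad\text{ whenever }m=\max_{\partial B_\rho(x)}w_0\le T.
\end{equation}
For $0\le t<T<+\infty$, these two facts give
$$\{w_0\le t\}=\big\{x:\ \overline{B_{T-t}(x)}\subset\{w_0\le T\}\big\},$$
and the set on the right is convex.

Finally, let $T=+\infty$ and $w_0(x)>0$. For each $\rho$, \eqref{ExactAscent} gives $\omega_\rho\in\Sph$ with $w_0(x+\rho\omega_\rho)\ge w_0(x)+\rho$. Hence
$$w_0(y)\ge w_0(x)+\rho-|y-x-\rho\omega_\rho|\text{ for all $y$.}$$
Letting $\rho\to+\infty$ along a sequence, we obtain $w_0(y)\ge w_0(x)+\omega\cdot(y-x)$. At a zero of $w_0$, the constant $0$ is a supporting function. So $w_0$ has a supporting affine function at every point, and it is convex.
\end{proof}

We can now prove the proposition.

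\begin{proof}[Proof of Proposition \ref{BlowUp}]
Convexity is contained in Lemma \ref{QuasiConvex}. If $\xi\in\Mon$, then $u(r\xi)=0$ for small $r>0$, so $\xi\in K_0$.

Now suppose that $B_{4s}(\xi)\subset K_0$. Since $0\in\partial K_0$, we have $|\xi|\ge4s$. Fix
$$0<b\le\frac{s^2}{32dL|\xi|},\quad\text{ with $b<T$ if $T>0$.}$$

\textit{Claim:} There are arbitrarily large $j$, and levels $t^j\in(0,r_jb]$, such that
$$u+2r_j\xi\cdot\nabla u\le0\text{ on }B_{2sr_j}\cap\{w=t^j\}.$$

Given this, we apply Lemma \ref{ImproveMonotonicity} in $B_{2sr_j}$ with $A=2r_j|\xi|$. It gives $\xi\cdot\nabla u\le0$ in $B_{sr_j}\cap\{w\le t^j\}$. This is a neighborhood of $0$, so $\xi\in\Mon$.

\textit{Case 1: $T=0$.}

Take $t^j=r_jb$, and let $v_j\to v$ be as in Lemma \ref{QuasiConvex} with $t=b$. By \eqref{Vanishing}, $v=0$ in $B_{4s}(\xi)$. For $x\in B_{2s}$, convexity gives
$$v(x)+\xi\cdot\nabla v(x)\le v(x+\xi)=0.$$
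Thus $v_j+2\xi\cdot\nabla v_j\le-1+o(1)$ on $B_{2s}\cap\{v_j=1\}$, which proves the \textit{Claim}.

\textit{Case 2: $T>0$.}

Take for $t^j$ the good level associated with $r=r_jb$, and let $e=-\xi/|\xi|$. Suppose that the inequality in the \textit{Claim} fails at a point $r_jx_j$ for all large $j$. As $b\le2|\xi|$, inequality \eqref{OptionA} fails at this point for every $\eta\in(0,1)$. Since $\ell(r_jb)/(r_jb)\to0$, Lemma \ref{Direction} gives \eqref{OptionB} with $\eta=\eta_j\to0$.

In the limit, we find $x\in\overline{B_{2s}}$ and $\omega\in\Sph$ such that, with $\rho=\frac{b}{8L}$,
$$w_0(x)\le b/2,\qquad\omega\cdot\xi\ge0,\qquad w_0(x+\rho\omega)\ge w_0(x)+\rho.$$
In $\overline{B_{2\rho}(x)}$ we have $w_0<T$, so $w_0$ is $1$-Lipschitz there. Hence $w_0>w_0(x)$ in the open ball $B_\rho(x+\rho\omega)$.

On the other hand, the convex set $\{w_0\le w_0(x)\}$ contains both $x$ and the point $x+\xi+s\omega\in B_{4s}(\xi)$. Since $\omega\cdot(\xi+s\omega)>0$, the segment between them enters $B_\rho(x+\rho\omega)$. This is a contradiction.
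\end{proof}

\section{Regularity of the free boundary}
We first deduce Theorem \ref{FirstResult}, and then turn to the role of condition \eqref{Wiener}.

\begin{proof}[Proof of Theorem \ref{FirstResult}]
Let $x_0=0$. For a blow-up along $r_j$, all limit points of the sets $K/r_j$ lie in $K_0$. With \eqref{Vanishing} and $|\partial K_0|=0$, we get
$$r_j^{-d}|K\cap B_{r_j}|\to|K_0\cap B_1|.$$

If $\Mon$ has empty interior, then so does every $K_0$ by Proposition \ref{BlowUp}. Thus $\Theta(0)=0$.

Otherwise, the same proposition shows that every $K_0$ equals the convex cone
$$\Tan=\overline\Mon,\quad\text{ and that }\Int\Tan\subset\Mon.$$
So $K/r\to\Tan$, locally in measure and in the Hausdorff distance. Since $0\in\partial\Tan$, the density exists and lies in $(0,\frac12]$.

A compact subset of $\Int\Tan$ lies in the convex hull of finitely many points of $\Int\Tan$. Therefore,
\begin{equation}\label{UniformCone}
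\text{for compact $Q\subset\Int\Tan$, there is $r>0$ with $\max_{\xi\in Q}\,\xi\cdot\nabla u\le0$ in $B_r$.}
\end{equation}
Taking a ball for $Q$, we see that $u$ is monotone along an open cone of directions near $0$. Hence $K$ is a Lipschitz subgraph there.

It remains to cover the edge points. At such a point $x$, the tangent cone has interior and is not a half-space, so it has two linearly independent outer normals. We can approximate them by unit vectors $\nu_1,\nu_2$ from a fixed countable dense set, and find an integer $k$, such that $\nu_1\wedge\nu_2\ne0$ and
$$(y-x)\cdot\nu_i\le\tfrac14|\nu_1\wedge\nu_2|\,|y-x|\quad\text{ for $y\in K\cap B_{1/k}(x)$ and $i=1,2$.}$$
Suppose that two edge points $x,y$ share the triple $(\nu_1,\nu_2,k)$, and that $|x-y|<1/k$. Then the same bound holds for $|(y-x)\cdot\nu_i|$. So $y-x$ lies in a closed cone that meets the span of $\nu_1,\nu_2$ only at the origin. The points with a given triple are therefore locally contained in a Lipschitz graph over the orthogonal complement of this span.
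\end{proof}

To exclude edges, we use the Harnack inequality to enlarge the cone of monotonicity from one scale to the next, following the idea of \cite{C2}. The gain is exponentially small in $r/\ell(r)$, which is the source of the integrals $J_A$.

\begin{prop}\label{NoEdge}
If some solution has an edge point, then $J_A<+\infty$ for some $A$.
\end{prop}

\begin{proof}
Let $u\in\Sol_L(B_R)$ have an edge point at $0$, with tangent cone $\Tan$. In this proof, $r$ is small, and constants may depend on $u$ but not on $r$.

\textit{Step 1: The defect of monotonicity.}

There is a unit vector $\xi\in\partial\Tan$ with $-\xi\notin\Tan$. Otherwise $\partial\Tan$ would lie in the proper subspace $\Tan\cap(-\Tan)$, and $\Tan$ would be a half-space. Fix also a unit vector $e\in\Int\Tan$, and note that $-e\notin\Tan$.

The vector $\xi+\theta e$ lies in $\Int\Tan$ for $\theta>0$, and outside $\Tan$ for $\theta<0$. So for small $r$ we have $e\cdot\nabla u\le0$ in $B_r$, and
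$$\theta(r)=\min\{\theta:\ (\xi+\theta e)\cdot\nabla u\le0\text{ in }B_r\}$$
is well defined. It is non-negative and non-decreasing, and it tends to $0$ with $r$. Put
$$\xi_r=\xi+\theta(r)e\quad\text{ and }\quad v=-\xi_r\cdot\nabla u\ge0\text{ in $B_r$.}$$

\textit{Step 2: A lower bound for $v$ on a level set.}

Every blow-up is positive outside $\Tan$. So $w(-\frac r2e)\ge2c_1r$ for some $c_1>0$. With $s=\min\{\frac18,\frac{c_1}{2L}\}$, this gives
$$w\ge c_1r\text{ in }B_{2sr}(-\tfrac r2e).$$
In the same way, $w(-sr\xi_r)\ge2c_2r$ for some $c_2>0$. Let
$$\eta=\min\Big\{c_1,c_2,\frac{s^2}{16dL}\Big\},\qquad t=\eta r,\qquad\lambda=\ell(t/2).$$
Along the segment from $0$ to $-sr\xi_r$, the function $u$ is non-decreasing, and it passes from $U(t)$ to $U(2t)\ge2U(t)$. Hence there is $y\in B_{2sr}$ with
$$w(y)\ge t\quad\text{ and }\quad rv(y)\ge U(t).$$

Take any $x\in B_{2sr}\cap\{w=t\}$. The polygonal path through $x$, $x-\frac r2e$, $y-\frac r2e$ and $y$ has length at most $2r$, and it lies in $B_{3r/4}\cap\{w\ge t\}$. Within distance $2\lambda/L$ of this path, we have $w\ge t/2$. There, by Lemma \ref{Profile},
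$$\Delta v=f'(u)v\quad\text{ with }\quad0\le f'(u)\le f(u)/u\le\lambda^{-2}.$$
The Harnack inequality, applied along a chain of balls of radius $\lambda/L$, gives $v(x)\ge e^{-Cr/\lambda}v(y)$. At the point $x$, we also have $u+r|\nabla u|\le(1+Lr/\lambda)U(t)$. After increasing $C$, we conclude that
\begin{equation}\label{LevelBound}
u+r|\nabla u|\le\Lambda rv\text{ on }B_{2sr}\cap\{w=t\},\quad\text{ where }\Lambda=e^{Cr/\lambda}.
\end{equation}

\textit{Step 3: The gain.}

Let $\zeta=r(\Lambda\xi_r-e)$. Then $\zeta\cdot\nabla u\le r|\nabla u|$ in $B_r$. By \eqref{LevelBound}, we have $u+\zeta\cdot\nabla u\le0$ on $B_{2sr}\cap\{w=t\}$. Lemma \ref{ImproveMonotonicity} with $A=r$ gives $\zeta\cdot\nabla u\le0$ in $B_{\sigma r}$, where $\sigma=\eta/L$. In other words,
$$\exp\Big(-\frac{Cr}{\ell(\eta r/2)}\Big)\le\theta(r)-\theta(\sigma r).$$
The integral of the right-hand side against $dr/r$ over $(0,r_0)$ is at most $\theta(r_0)\log\frac1\sigma$. Thus $J_A<+\infty$ for $A=2C/\eta$.
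\end{proof}

\begin{proof}[Proof of Theorem \ref{SecondResult}]
By Lemma \ref{WienerLem}, condition \eqref{Wiener} implies $J_A=+\infty$ for all $A$. So there are no edge points.

Let $\Theta(x_0)>0$. Near $x_0$, the set $K$ is a Lipschitz subgraph, so every nearby $x\in\Gamma$ has positive density. Its tangent cone is then a half-space, with outer normal $\nu_x$. Given $\delta>0$, \eqref{UniformCone} shows that in a neighborhood of $x$ we have $D_eu\ge0$ for all $e\in\Sph$ with $e\cdot\nu_x\ge\delta$. Consequently,
$$|(y-y')\cdot\nu_x|\le\delta|y-y'|\quad\text{ for all $y,y'\in\Gamma$ close to $x$.}$$
So the graph is differentiable at each such $x$, and its normal is continuous there.
\end{proof}

\section{Free boundaries with edges}
This last section is devoted to Theorem \ref{ThirdResult}. We assume that $I_{\eps_0}<+\infty$ and $a:=\sin\alpha<\eps_0^2$. By Lemma \ref{WienerLem},
\begin{equation}\label{Eikonal}
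\ell(r)/r\to0\text{ as $r\to0$.}
\end{equation}

The model for $w$ near an edge is
$$\phi(x)=\max\{0,\ \nu_+\cdot x,\ \nu_-\cdot x\},\quad\text{ where }\nu_\pm=\sin\alpha\,e_1\pm\cos\alpha\,e_d.$$
Its zero set is a wedge of density $\alpha/\pi$. Fix $\eps<\eps_0$ with $a<\eps^2$, and then $q$ with
$$a/\eps<q<\eps.$$
Let $N=2+1/q$, and let $G_\pm=\{x:\ \nu_\pm\cdot x\ge q|x|\}$. These two cones stay away from the hyperplane $\{x_d=0\}$, since
\begin{equation}\label{Separation}
\pm2x_d\cos\alpha=(\nu_\pm-\nu_\mp)\cdot x\ge2(q-a)|x|\text{ in $G_\pm$.}
\end{equation}
All constants in this section may depend on $d$, $f$, $\alpha$, $\eps_0$, $\eps$ and $q$.

We consider $u\in\Sol_2(B_{N\rho})$ with
\begin{equation}\label{Tip}
u(0)=0,\quad\text{ and }\quad u>0\text{ on }B_{N\rho}\cap\{x_1e_1+x_de_d:\ x_1>0\}.
\end{equation}
The main point is that closeness to $\phi$ at one small scale persists at all smaller scales.

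\begin{prop}\label{Persistence}
There is $\sigma\in(0,1)$ such that for each small $\delta>0$, we can find $\delta_1,\rho_1>0$ with the following property.

Suppose that $\rho\le\rho_1$, that $u\in\Sol_2(B_{N\rho})$ satisfies \eqref{Tip}, and that $|w-\phi|\le\delta_1\rho$ in $B_{N\rho}$. Then
$$|w-\phi|\le\delta\sigma^k\rho\text{ in $B_{N\sigma^k\rho}$, for all $k\ge0$.}$$
\end{prop}

We iterate two conditions. The first controls the values of $w$:
\begin{equation}\label{Close}
|w-\phi|\le\delta\rho\text{ in $B_{N\rho}$.}
\end{equation}
The second controls the direction of $\nabla u$ on two pieces of a good level set, $\Sigma_\rho^\pm=G_\pm\cap\overline{B_{\rho/q}}\cap\{w=t_\rho\}$. For a parameter $\theta>0$, it reads
\begin{equation}\label{Tilt}
D_eu\le\theta D_{\nu_\pm}u\text{ on $\Sigma^\pm_\rho$, for all unit vectors $e\perp\nu_\pm$.}
\end{equation}
In the next three lemmata, $u\in\Sol_2(B_{N\rho})$ satisfies \eqref{Tip}. In particular, $|x|\ge\rho/8$ on $\Sigma^\pm_\rho$.

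\begin{lem}\label{Start}
Given $\gamma\in(0,1]$, suppose that \eqref{Close} holds with $\delta$ and $\rho$ small, depending on $\gamma$. Then
$$\rho D_eu\ge u\text{ on $\Sigma_\rho^\pm$, for all $e\in\Sph$ with $e\cdot\nu_\pm\ge\gamma$.}$$
\end{lem}

\begin{proof}
Fix $\eta\in(0,q-a)$ with $\eta+2\sqrt\eta<\gamma$, and let $\delta\le\eta/32$. By \eqref{Eikonal}, Lemma \ref{Direction} applies with $r=\rho$ at any $x\in\Sigma^+_\rho$. It suffices to exclude \eqref{OptionB}.

If \eqref{OptionB} holds, then \eqref{Close} gives
$$\phi(x+\tfrac{\rho}{16}\omega)\ge\nu_+\cdot x+(1-2\eta)\tfrac{\rho}{16}>0.$$
By \eqref{Separation}, we have $\nu_-\cdot x\le\nu_+\cdot x-(q-a)\rho/4$. So the maximum defining $\phi$ on the left is attained by $\nu_+$, and $\nu_+\cdot\omega\ge1-2\eta$. Then $|\omega-\nu_+|\le2\sqrt\eta$, and $e\cdot\nu_+\le\eta+2\sqrt\eta<\gamma$, a contradiction. The argument on $\Sigma^-_\rho$ is symmetric.
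\end{proof}

The loss in \eqref{Tilt} from one scale to the next is
$$\mu(\rho)=5\rho\sup_{\delta\rho\le s\le\rho}\frac{U'(s)}{U(s/\eps)}.$$
These losses are summable. Indeed, let $\beta=\sqrt{\eps_0/\eps}>1$. Convexity gives $(\beta-1)sU'(s)\le U(\beta s)$. For $\frac{s}{\beta\eps}\le r\le\frac s\eps$, we have $U(\beta s)/U(s/\eps)\le U(\eps_0r)/U(r)$. Since $\beta\eps<1$, it follows that
$$\mu(\rho)\le\frac C\delta\int_{\delta\rho}^{\rho/\eps}\frac{U(\eps_0r)}{U(r)}\frac{dr}{r}.$$
For fixed $\delta,\sigma\in(0,1)$, the assumption $I_{\eps_0}<+\infty$ now gives
\begin{equation}\label{TotalLoss}
\sum_{k\ge0}\mu(\sigma^k\rho)\to0\text{ as $\rho\to0$.}
\end{equation}

\begin{lem}\label{Propagation}
There are constants $\kappa\in(0,1)$ and $C_*$ such that the following holds for small $\delta$, and for $\rho$ small depending on $\delta$. Suppose that \eqref{Close} and \eqref{Tilt} hold with $\theta\le\frac12$. Then for all unit vectors $e\perp\nu_\pm$,
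$$D_eu\le(\theta+\mu(\rho))D_{\nu_\pm}u\text{ in }G_\pm\cap\{C_*\delta\rho\le|x|\le\kappa\rho\}.$$
\end{lem}

\begin{proof}
We treat the sign $+$. We may assume that $\mu=\mu(\rho)\le\frac12$. Let
$$E=B_{\rho/q}\cap\{x_d>0\}\cap\{w<t_\rho\},\qquad z=u+\frac\rho\mu\big(D_eu-(\theta+\mu)D_{\nu_+}u\big).$$
By Lemma \ref{Tangent}, $z$ is a subsolution. In $\overline E$, we have $u\le\rho U'(w)$ and $|\nabla u|\le2U'(w)$. The definition of $\mu$ then gives
\begin{equation}\label{CrudeBound}
z\le\frac{5\rho}{\mu}U'(w)\le U\big(\max\{w,\delta\rho\}/\eps\big)\text{ in $\overline E$.}
\end{equation}

Define
$$\kappa=\min\Big\{\frac19,\ \frac14\Big(\frac1q-\frac1\eps\Big)\Big\},\qquad\psi(x)=\max\Big\{\frac a\eps|x|,\ |x|-\kappa\rho\Big\}.$$
We examine the four parts of $\partial E$.

On $\{x_d=0\}$, we have $w\le a|x|+\delta\rho$. So $w/\eps\le\psi+\delta\rho/\eps$.

On $\partial B_{\rho/q}$, we have $w/\eps\le\rho/\eps\le|x|-\kappa\rho\le\psi$.

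On $\{w=t_\rho\}\setminus G_+$, we have $t_\rho\le q|x|+\delta\rho$. As $t_\rho\ge\rho/4$, this gives $w/\eps\le t_\rho/q-\kappa\rho\le\psi+\delta\rho/q$.

On $\Sigma^+_\rho$, condition \eqref{Tilt} and Lemma \ref{Start} give $z\le u-\rho D_{\nu_+}u\le0$.

With \eqref{CrudeBound}, we conclude that $z\le U(\psi+C\delta\rho)$ on $\partial E$. We apply Lemma \ref{Barrier} with $m=\rho/\eps$. By \eqref{Eikonal}, $\ell(m)\le\delta^2\rho$ for small $\rho$. So, with a larger $C$,
$$z\le U(\psi+C\delta\rho)\text{ in $E$.}$$

Now let $x\in G_+$ with $0<|x|\le\kappa\rho$. Then $x\in E$, because $x_d>0$ and $w(x)\le2\kappa\rho<t_\rho$. Moreover, $\psi(x)=\frac a\eps|x|$, while $w(x)\ge q|x|-\delta\rho$. Since $q>a/\eps$, we get $z(x)\le u(x)$ once $|x|\ge C_*\delta\rho$ with $C_*$ large. This is the desired inequality.
\end{proof}

The control on directions restores \eqref{Close} at a smaller scale, with no loss.

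\begin{lem}\label{Iteration}
There is $\sigma\in(0,1)$ such that for each small $\delta$, we can find $\theta_0\in(0,\frac12]$ with the following property. If \eqref{Close} and \eqref{Tilt} hold with $\rho,\theta\le\theta_0$, then they also hold with $(\rho,\theta)$ replaced by $(\sigma\rho,\theta+\mu(\rho))$.
\end{lem}

\begin{proof}
Choose $s>0$ such that the balls $B^\pm=B_{2s}(\frac\kappa2\nu_\pm)$ lie in $G_\pm\cap\{\frac\kappa4\le|x|\le\kappa\}$, and let $\sigma=\frac{s}{2N}$.

On $\Sigma^\pm_{\sigma\rho}$, we have $\sigma\rho/8\le|x|\le\kappa\rho$. So Lemma \ref{Propagation} gives \eqref{Tilt} at the new scale when $C_*\delta\le\sigma/8$.

For \eqref{Close}, we fix a small $\delta$ and argue by compactness. Take solutions $u_j$ that satisfy the hypotheses with $\rho_j,\theta_j\to0$. A subsequence of $w_j(x)=W(u_j(\rho_jx))/\rho_j$ converges uniformly in $B_N$ to some $w_0$. It suffices to show that $w_0=\phi$ in $B_s$.

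We have $w_0(0)=0$ and $|w_0-\phi|\le\delta$. By \eqref{Eikonal} and Proposition \ref{Gradient}, $w_0$ is $1$-Lipschitz. Together with \eqref{Ascent}, this shows that if $w_0(x)>0$ and $\overline{B_r(x)}\subset B_N$, then
\begin{equation}\label{UnitAscent}
w_0(x+r\omega)=w_0(x)+r\text{ for some $\omega\in\Sph$.}
\end{equation}

In $B^\pm$, we have $w_0\ge q\kappa/4-\delta>0$. By Lemma \ref{Propagation}, $w_0$ is a non-decreasing function of $\nu_\pm\cdot x$ there. By \eqref{UnitAscent}, its slope is $1$. So there are constants $c_\pm$ with
$$w_0=\nu_\pm\cdot x-c_\pm\text{ in $B^\pm$.}$$

Let $x\in B_s$. For both signs,
$$w_0(x)\ge w_0(x+\tfrac\kappa2\nu_\pm)-\tfrac\kappa2=\nu_\pm\cdot x-c_\pm.$$
If $w_0(x)>0$, take $\omega$ from \eqref{UnitAscent} with $r=\kappa/2$. As $\phi$ is subadditive, $\phi(\omega)\ge1-4\delta/\kappa$. Thus $|\omega-\nu_\pm|^2\le8\delta/\kappa$ for one of the signs. For small $\delta$, the point $x+\frac\kappa2\omega$ lies in the corresponding ball $B^\pm$, which gives $w_0(x)\le\nu_\pm\cdot x-c_\pm$. We have shown that
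$$w_0=\max\{0,\ \nu_+\cdot x-c_+,\ \nu_-\cdot x-c_-\}\text{ in $B_s$.}$$

Since $w_0(0)=0$, we have $c_\pm\ge0$. Suppose that $c_->0$. Then $w_0$ vanishes in $\{\nu_+\cdot x<0\}$ near the origin. This open set contains points $x_1e_1+x_de_d$ with $x_1>0$. By Corollary \ref{NonDeg}, $w_j$ vanishes at such a point for large $j$, contradicting \eqref{Tip}. So $c_-=0$, and in the same way $c_+=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Persistence}]
Let $\sigma$ and $\theta_0$ be as in Lemma \ref{Iteration}, and let $\theta=\theta_0/2$. For a unit vector $e\perp\nu_\pm$, the normalization of $\theta\nu_\pm-e$ has component at least $\theta/2$ along $\nu_\pm$. So Lemma \ref{Start} gives \eqref{Tilt} at the scale $\rho$, if $\delta_1\le\delta$ and $\rho_1\le\theta_0$ are small.

By \eqref{TotalLoss}, we may also assume that $\sum_k\mu(\sigma^k\rho)\le\theta_0/2$. Then Lemma \ref{Iteration} can be applied at every scale $\sigma^k\rho$.
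\end{proof}

It remains to find solutions to which the proposition applies.

\begin{proof}[Proof of Theorem \ref{ThirdResult}]
We work in small copies of a fixed domain, where $w$ is close to a distance function.

\textit{Step 1: The domain.}

Fix $1<R<\min\{2,1/a\}$. The edge of the wedge $\{\phi<1\}$ is at distance $1/a$ from the origin. By truncating and rounding this wedge, we get a smooth bounded convex domain $\Omega_0$ that coincides with it in $B_R$. The function
$$\psi=\big(1-\dist(\cdot,\R^d\setminus\Omega_0)\big)_+$$
equals $\phi$ in $B_{8s}$, where $s=(R-1)/16$.

For $j\ge2$, let $r_j=1/j$. Let $u_j$ be any solution in $r_j\Omega_0$, continuous up to the boundary, whose boundary values lie between $U((1-\frac1j)r_j)$ and $U((1+\frac1j)r_j)$. Since the sequence $u_j$ is arbitrary, it suffices to show that $u_j$ satisfies the conclusion of the theorem for all large $j$.

\textit{Step 2: The limit.}

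We claim that $w_j(x)=W(u_j(r_jx))/r_j$ converges to $\psi$ uniformly in $\Omega_0$. The upper bound follows from Lemma \ref{Barrier} and \eqref{Eikonal}. For the lower bound, let $y\in\partial\Omega_0$ have outer normal $\nu$. As $\Omega_0$ is convex, comparison with a one-dimensional solution gives
$$w_j(x)\ge1-\tfrac1j+\nu\cdot(x-y)\text{ in $\Omega_0$.}$$
We take for $y$ a boundary point closest to $x$.

By Proposition \ref{Gradient} and \eqref{Eikonal}, we also have $|\nabla w_j|\le2$ in $B_{4s}$ for large $j$.

\textit{Step 3: The edge points.}

For $y\in B_s$ with $y_1=y_d=0$, consider the square
$$Q_y=\{y+x_1e_1+x_de_d:\ |x_1|,|x_d|\le s\}.$$
For each $\eta\in(0,s)$, Corollary \ref{NonDeg} gives $w_j(y-\eta e_1)=0$ for large $j$, uniformly in $y$. Let $p=p_j(y)$ be a point of $Q_y\cap\{w_j=0\}$ with the largest first coordinate. Then $p\cdot e_1\ge-o(1)$ and $\phi(p)=o(1)$. Hence $p\to y$, uniformly in $y$.

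Fix a small $\delta$, and let $\rho=\frac{sr_j}{2N}$. For large $j$ and all $y$, the function $u_j(r_jp+\cdot)$ belongs to $\Sol_2(B_{N\rho})$ and satisfies \eqref{Tip}. In particular, $r_jp$ is a free boundary point. Since $\phi(y+\cdot)=\phi$, the remaining hypotheses of Proposition \ref{Persistence} hold as well.

Rescale the dead core around $r_jp$ by $\sigma^k\rho$. Inside $B_1$, the resulting set is contained in $\{\phi\le\delta\}$. By Corollary \ref{NonDeg}, it contains every $x\in B_1$ with $B_{2\sqrt d\delta}(x)\subset\{\phi=0\}$. Letting $k\to+\infty$ and using Theorem \ref{FirstResult}, we obtain
$$|\Theta(r_jp)-\alpha/\pi|\le C\delta<\tau$$
if $\delta$ was chosen small enough.

The points $r_jp_j(y)$ project orthogonally onto a ball in $\{x_1=x_d=0\}$, which is a single point when $d=2$. Therefore they form a set of positive $\mathcal{H}^{d-2}$-measure.
\end{proof}

\end{document}
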